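\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\de}{\delta}
\newcommand{\di}{\partial_\infty}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\asdim}{\operatorname{asdim}}
\newcommand{\lasdim}{\operatorname{\ell-asdim}}
\newcommand{\ldim}{\operatorname{\ell-dim}}
\newcommand{\udim}{\operatorname{udim}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\vcd}{\operatorname{vcd}}

\begin{document}

\title{Exact asymptotic dimensions of products of hyperbolic spaces and of groups}
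\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the asymptotic dimension of every finite product of unbounded geodesic hyperbolic spaces, and prove Lebedeva's conjecture that $\ldim(Y\times[0,1])=\ldim Y+1$. For a group $\Ga$ with a finite classifying space and $\asdim\Ga<\infty$ we show that $\asdim\Ga$ is $\cd\Ga$ or $\cd\Ga+1$. The first value is taken by CAT(0) and automatic groups; the same argument computes the asymptotic dimension of mapping class groups. The second value also occurs: we construct a finite aspherical 2-complex whose fundamental group satisfies $\asdim\Ga=\asdim(\Ga\times\Z)=3$.
\end{abstract}

\section{Introduction}

Our aim is to replace the known estimates for the asymptotic dimension of a product of hyperbolic spaces by an exact formula, and to find how far the resulting formula for hyperbolic groups extends to other groups.

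For hyperbolic spaces $X_1,\dots,X_n$ with base points, let $S_i(r)\subset X_i$ be the sphere of radius $r$ with the induced metric. Fix visual metrics on the boundaries and consider the families
$$\cS=\{S_1(r_1)\times\dots\times S_n(r_n):r_i\ge0\},\qquad
\cB=\{a_1\di X_1\times\dots\times a_n\di X_n:a_i\ge1\},$$
where $aY$ is $Y$ with its metric multiplied by $a$. Dimensions of families are always meant uniformly; see sect.~\ref{s:dim}.

Lebedeva \cite{Le} bounded $\asdim(X_1\times\dots\times X_n)$ above by $\ldim\cB+n$ for visual spaces, and below by $\ldim(\di X_1\times\dots\times\di X_n\times[0,1]^n)$ for geodesic ones. The upper bound for $n=1$ is due to Buyalo \cite{Bu}. For one geodesic space, Metaftsis and Tselekidis \cite{MT} recently showed that the asymptotic dimension is $\asdim\cS$ or $\asdim\cS+1$.

\begin{thm}\label{t:hyp}
Let $X$ be the product of unbounded geodesic Gromov hyperbolic spaces $X_1,\dots,X_n$. Then
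$$\asdim X=\lasdim X=\asdim\cS+n.$$
If the $X_i$ are visual, this number equals $\ldim\cB+n$.
\end{thm}

Thus for geodesic spaces the hypothesis of \cite[Theorem~1.1]{Le} is necessary as well as sufficient. No properness, visuality or self-similarity is needed for the first formula. For one visual factor we get $\asdim X=\ldim\di X+1$. The key point is the following statement, conjectured in \cite{Le} for compact $Y$. Its large-scale analogue was proved for cocompact spaces in \cite{DS}.

\begin{thm}\label{t:morita}
For every nonempty metric space $Y$ we have
$$\ldim(Y\times[0,1])=\ldim Y+1.$$
\end{thm}

For hyperbolic groups, \cite{BL,Le} give $\asdim\Ga=\dim\di\Ga+1$ and $\asdim(\Ga_1\times\Ga_2)=\dim(\di\Ga_1\times\di\Ga_2)+2$. By \cite{BM}, the first formula says that $\asdim\Ga$ equals
$$d(\Ga)=\sup\{k:H^k(\Ga;\Z\Ga)\ne0\}.$$
For a group of type $FP_\infty$ with $\vcd\Ga<\infty$ one has $d(\Ga)=\vcd\Ga$. Dranishnikov \cite{Dr1} raised two questions. Is $\asdim\Ga=\cd\Ga$ for torsion-free finitely presented groups of finite asymptotic dimension? Is $\asdim(\Ga\times\Z)=\asdim\Ga+1$ for finitely generated groups? The lower bound for $\asdim$ by cohomological dimension is known, see \cite{Dr1,Ma}.

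We call a \emph{descent} on a group $\Ga$ with a word metric a function $\lambda:\Ga\to\Z$ (the height) together with maps $D_t:\Ga\to\Ga$, $t=0,1,2,\dots$, such that for some $C$ the function $\lambda$ and all $D_t$ are $C$-Lipschitz, and
$$\dist(x,D_tx)\le Ct,\qquad|\lambda(D_tx)-\lambda(x)+t|\le C.$$
Infinite hyperbolic, CAT(0) and automatic groups have descents (Lemma~\ref{l:descent}). If $\Ga_1$ has a descent, so does $\Ga_1\times\Ga_2$ for any finitely generated $\Ga_2$.

\begin{thm}\label{t:groups}
Let $\Ga$ be a group of type $FP_\infty$ with $\asdim\Ga<\infty$, and let $d=d(\Ga)$. Then
\begin{itemize}
\item[(1)] $d\le\asdim\Ga\le d+1$;
\item[(2)] $\asdim\Ga=d$ if $\Ga$ has a descent, or if $H^d(\Ga;\Z\Ga)\cong\Z$;
\item[(3)] $\asdim(\Ga\times\Z)=d+1$.
\end{itemize}
\end{thm}

\begin{cor}\label{c:cat}
Let $\Ga_1,\dots,\Ga_n$ be infinite groups of finite asymptotic dimension acting geometrically on proper CAT(0) spaces $Y_1,\dots,Y_n$. Then
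$$\asdim(\Ga_1\times\dots\times\Ga_n)=\dim(\di Y_1\times\dots\times\di Y_n)+n.$$
\end{cor}

The upper bound in (1) is attained, so both of Dranishnikov's questions have negative answers.

\begin{thm}\label{t:example}
There is a finite aspherical 2-complex whose fundamental group $\Ga$ satisfies $\asdim\Ga=\asdim(\Ga\times\Z)=3$.
\end{thm}

A metric space with $\asdim(X\times\R)=\asdim X$ was constructed in \cite{Dr1}. From that paper we take the idea of treating asymptotic dimension by obstruction theory with bounded integer cochains. What we add is a way to obtain the required bound, by rounding real cochains.

\section{Preliminaries}

\subsection{Coverings and dimensions}\label{s:dim}

We write $|xy|$ for distance and give products the $l_\infty$-metric. An \emph{$(L,M,k)$-covering} is a covering by sets of diameter $\le M$, divided into $k$ colors so that distinct members of one color are at distance $\ge L$. Let $\cF$ be a family of nonempty metric spaces, possibly a single space. Each of the following dimensions of $\cF$ is at most $k$ if all members have $(L,M,k+1)$-coverings for the indicated pairs:
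\begin{itemize}
\item $\asdim$: for every $L$, with some $M$;
\item $\lasdim$: with $M=CL$, for some $C$ and all large $L$;
\item $\udim$: for every $M>0$, with some $L>0$;
\item $\ldim$: with $L=M/C$, for some $C$ and all small $M>0$.
\end{itemize}
As is well known, one obtains the same dimensions from open coverings of multiplicity $\le k+1$, mesh $\le M$ and Lebesgue number $\ge L$, see \cite{BS}.

Suppose $\cF$ is closed under $Y\mapsto aY$ for $a\ge1$. Rescaling shows that $\udim\cF=\ldim\cF$, and that this number is at most $k$ as soon as all members have $(L,M,k+1)$-coverings for one pair $L,M>0$.

We use the following case of the Hurewicz theorem of \cite{BDLM}. Let $f:X\to\R^n$ be Lipschitz. Suppose that for some $C$ and all $L,R\ge1$ the preimage of every cube with side $R$ has an $(L,C(L+R),k+1)$-covering. Then $\lasdim X\le k+n$.

\subsection{Hyperbolic spaces}

Let $X$ be a geodesic $\de_0$-hyperbolic space with base point $o$ and Gromov product $(x|y)$. Fix a geodesic from $o$ to each $x$, and let $x(t)$ be its point at distance $t$ from $o$. Applying the hyperbolicity inequality twice gives
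\begin{equation}\label{e:tree}
\bigl|\,|x(t)y(t)|-2\max\{0,t-(x|y)\}\bigr|\le4\de_0
\end{equation}
for $t\le\min\{|ox|,|oy|\}$. For small $\kappa>0$, the usual chain construction \cite[Ch.~2]{BS} gives a metric $\rho$ on $X$ with
\begin{equation}\label{e:rho}
\tfrac12e^{-\kappa(x|y)}\le\rho(x,y)\le e^{-\kappa(x|y)}\qquad(x\ne y).
\end{equation}
The space is \emph{visual} if there is $D$ such that for each $x$ some $\xi\in\di X$ satisfies $(x|\xi)\ge|ox|-D$.

\subsection{Chains on a group}

Let $\Ga$ be of type $FP_\infty$, with a left-invariant word metric. We use two free resolutions of $\Z$ over $\Z\Ga$. The first, $F$, is finitely generated in each degree. Thus $F_k$ has a $\Z$-basis $\Ga\times\{\text{finite set}\}$; its elements are called cells, and a cell $(x,\cdot)$ is \emph{located} at $x$ and has diameter $0$. The second, $B$, is the standard resolution. Its cells are the tuples $(x_0,\dots,x_k)$, located at $x_0$ and having the obvious diameter.

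Cochains are arbitrary real functions on cells, $\de$ is the coboundary, and $\|\cdot\|$ is the supremum norm. The finitely supported integer cochains on $F$ compute $H^*(\Ga;\Z\Ga)$.

A homomorphism between such chain groups is \emph{controlled} if for every $r$ there is $R$ with the following property. Each cell of diameter $\le r$ goes to a chain of $l_1$-norm $\le R$, whose cells have diameter $\le R$ and are located within distance $R$ of the given cell. Equivariant maps are controlled. We write $\simeq$ for chain homotopy through controlled homomorphisms.

Fix equivariant chain maps $\iota:F\to B$ and $\jmath:B\to F$ lifting the identity of $\Z$. Then $\jmath\iota\simeq1$ and $\iota\jmath\simeq1$. If $\psi:\Ga\to\Ga$ is at bounded distance from the identity, the prism homotopy gives $\psi_*\simeq1$ on $B$. Finally, fix a linear order on $\Ga$. Let $\nu:B\to B$ send a tuple with a repetition to $0$, and any other tuple to its increasing rearrangement times the sign of the permutation. The usual comparison of ordered and oriented chains gives $\nu\simeq1$.

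\section{Auxiliary facts}

\subsection{Products with a cube}

\begin{lem}\label{l:cube}
$\udim\{Y\times[0,1]^n:Y\in\cF\}=\udim\cF+n$ for every nonempty family $\cF$.
\end{lem}

\begin{proof}
If one side is finite, so is the other; assume this. Let $U$ be the disjoint union of the members of $\cF$, with metrics truncated at $1$ and distance $1$ between different members. Then $\udim U=\udim\cF$.

The Samuel compactification $\sigma U$ is the spectrum of the algebra of bounded uniformly continuous functions on $U$. The number $\udim U$ is the large uniform dimension of $U$, and whenever it is finite it equals $\dim\sigma U$ \cite[Ch.~V]{Is}.

Bounded uniformly continuous functions on $U\times[0,1]^n$ are the same as continuous maps $[0,1]^n\to C(\sigma U)$. Hence $\sigma(U\times[0,1]^n)=\sigma U\times[0,1]^n$. It remains to apply Morita's theorem \cite{Mor}: $\dim(K\times[0,1])=\dim K+1$ for nonempty compact Hausdorff $K$.
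\end{proof}

\subsection{Cochains associated with a covering}\label{s:cochains}

Until sect.~\ref{s:blocks}, $\Ga$ is an infinite group of type $FP_\infty$ with $\asdim\Ga=n<\infty$, and $d=d(\Ga)$.

Take a $(3\La,M,n+1)$-covering of $\Ga$ with colors $0,\dots,n$. Let $A_i$ be the union of the members of color $i$. For each $x$ choose a member $U(x)\ni x$. Let $\phi(x)$ be its color, and let $\psi(x)\in U(x)$ be a point depending only on $U(x)$.

Define two maps from $\Ga$ to the standard simplex $\Delta^n\subset\R^{n+1}$. The point $v(x)$ is the vertex number $\phi(x)$. The point $f(x)$ has coordinates proportional to $\max\{0,1-\dist(x,A_i)/\La\}$. Define cochains on $B$ by
\begin{gather*}
c=\det(v(x_0),\dots,v(x_n)),\qquad c'=\det(f(x_0),\dots,f(x_n)),\\
\theta=\sum_{j=0}^{n-1}(-1)^j\det(f(x_0),\dots,f(x_j),v(x_j),\dots,v(x_{n-1})).
\end{gather*}
The determinant is a cocycle on tuples of points of $\Delta^n$. So $c$ and $c'$ are cocycles, $c$ is integer, and the prism formula gives
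\begin{equation}\label{e:prism}
c-c'=\de\theta,\qquad\|\theta\|\le n.
\end{equation}
The map $f$ is $O(1/\La)$-Lipschitz, so $c'=O(r/\La)$ on cells of diameter $\le r$.

Let $W(R)$ be the set of points within distance $\La+R$ of every $A_i$. If one of $c,c',\theta$ is nonzero on a cell of diameter $\le r$, that cell is located in $W(r)$. Indeed, otherwise all the determinants have a zero row.

\begin{lem}\label{l:homotopy}
We have $1\le d\le n$. There is a controlled homotopy $h$ on $F$ such that the chain map $\pi=1-\partial h-h\partial$ vanishes in degrees $d+1,\dots,n+1$.
\end{lem}

\begin{proof}
Let $k>n$, and take $\La$ larger than the diameters of the cells in $\iota(F_k)$. On each such cell $\psi$ takes at most $n+1$ values. So the chain map $\jmath\nu\psi_*\iota\simeq1$ vanishes on $F_k$, that is, $\partial h_k+h_{k-1}\partial=1$ on $F_k$ for some controlled $h_k,h_{k-1}$. Therefore $H^k(\Ga;\Z\Ga)=0$.

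Start with $k=n+1$ and descend. Suppose that $\partial h_{k+1}+h_k\partial=1$ on $F_{k+1}$ and $H^k(\Ga;\Z\Ga)=0$. Then $p=1-\partial h_k$ satisfies $p\partial=0$. So for the indicator $\tau^*$ of any $k$-cell $\tau$, the cochain $p^*\tau^*$ is a finitely supported integer cocycle. Since $p$ is controlled, there are finitely many of these up to translating $\tau$ to the identity. Hence $p^*\tau^*=\de u_\tau$ with $u_\tau$ integer, uniformly bounded, and supported uniformly near $\tau$. Setting $h_{k-1}^*\tau^*=u_\tau$ defines a controlled map with $\partial h_k+h_{k-1}\partial=1$.

The induction cannot pass $k=0$, because $H_0(F)=\Z$. So some $H^k(\Ga;\Z\Ga)$ is nonzero, and $k\ne0$ since $\Ga$ is infinite. Put $h=0$ in the remaining degrees.
\end{proof}

\subsection{Rounding}

We say that \emph{rounding holds in degree $k$} if for every $\eta>0$ there is $R$ with the following property. Every $k$-cochain $\beta$ on $F$ with integer $\de\beta$ can be written as
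$$\beta=\zeta+\de\gamma+(\text{integer cochain}),\qquad\de\zeta=0,\quad\|\zeta\|\le\eta,$$
with $\zeta$ and $\gamma$ supported within distance $R$ of the support of $\beta$.

\begin{lem}\label{l:round}
Rounding holds in degrees $d<k\le n$. It holds in degree $d$ if $\Ga$ has a descent or if $H^d(\Ga;\Z\Ga)\cong\Z$.
\end{lem}

\begin{proof}
For $d<k\le n$ we have $\beta=\de h^*\beta+h^*\de\beta$, so take $\zeta=0$.

Now let $k=d$. Write $\alpha\sim\alpha'$ if the difference is a coboundary plus an integer cochain. Since $\pi$ vanishes in degree $d+1$, the cochain $\pi^*\alpha$ is a cocycle for every $d$-cochain $\alpha$. If $\de\alpha$ is integer, then $\pi^*\alpha\sim\alpha$. Fix a large integer $T$. All cochains and primitives below are supported within a distance from the support of $\beta$ that depends only on $T$.

Suppose $\Ga$ has a descent, and put $\bar D_t=\jmath(D_t)_*\iota\simeq1$. There is $C_1$, \emph{independent of $t$}, such that $\bar D_t$ sends a $d$-cell of height $j$ to a chain of norm $\le C_1$ whose cells have heights within $C_1$ of $j-t$.

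Let $\beta_j$ be the restriction of $\beta$ to the cells of height $j$. Choose $0\le t_j<T$ with $j+t_j\in T\Z$. The locally finite sum
$$\alpha=\sum_j\bar D_{t_j}^*\pi^*\beta_j$$
is a cocycle cohomologous to $\pi^*\beta$. It is supported at heights within a distance from $T\Z$ that does not depend on $T$. Reduce its values modulo $1$ to $[-\frac12,\frac12)$ and apply $\pi^*$. We obtain a cocycle $\zeta_0\sim\beta$ with $\|\zeta_0\|\le C_2$, supported at heights within $C_2$ of $T\Z$. Here $C_2$ depends neither on $T$ nor on $\beta$. The average
$$\zeta=\frac1T\sum_{t=0}^{T-1}\bar D_t^*\zeta_0$$
is cohomologous to $\zeta_0$. On a given cell at most $2(C_1+C_2)+1$ terms of the sum are nonzero. So $\|\zeta\|=O(1/T)$.

Suppose $H^d(\Ga;\Z\Ga)\cong\Z$, and let $\omega$ be a finitely supported integer cocycle representing a generator. Let $\omega_x$ be its translate by $x$, with the sign chosen so that all $\omega_x$ represent the same class. Let $Y\subset\Ga$ be a maximal $(2T+1)$-separated set.

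Each $\pi^*\tau^*$ is cohomologous to an integer multiple of $\omega_y$, where $y\in Y$ is nearest to $\tau$. Only finitely many configurations occur up to translation, so the primitives have uniformly bounded supports. Hence $\beta\sim\sum_{y\in Y}a_y\omega_y$ with $|a_y|\le\frac12$. Replace each $\omega_y$ by the average of $\omega_x$ over the $T$-ball about $y$. These balls are disjoint and their cardinality tends to infinity with $T$, so the norm of the result tends to $0$.
\end{proof}

\begin{lem}\label{l:drop}
If $n>d$, rounding does not hold in degree $n-1$.
\end{lem}

\begin{proof}
Suppose it holds. Note that $n\ge2$. We show that $\asdim\Ga\le n-1$, which is a contradiction.

Fix $L$. Choose a uniformly bounded covering of multiplicity $\le n+1$ whose barycentric map $p:\Ga\to N$ to the nerve is $1/L$-Lipschitz; here $N$ has the $l_1$-metric. Choose a point $x_V$ in each member $V$, and let $r$ be twice the mesh. Take the cochains of sect.~\ref{s:cochains} for a very large $\La$.

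\emph{Step 1: a bounded integer primitive of $c$.} Write $1-\iota\jmath=\partial q+q\partial$ with $q$ equivariant, and put
$$\beta=\iota^*\theta+h^*\iota^*c',\qquad b'=\jmath^*h^*\iota^*c'+q^*c'.$$
Since $\pi$ vanishes in degree $n$, we have $\de h^*\iota^*c'=\iota^*c'$. With (\ref{e:prism}) this gives
$$\de\beta=\iota^*c,\qquad\de b'=c',\qquad\theta+b'=\jmath^*\beta+\de q^*\theta+q^*c.$$
Apply rounding to $\beta$, with $\eta=\eta(r)$ so small that $|\jmath^*\zeta|\le1$ on cells of diameter $\le r$. Let $\gamma'$ be $\jmath^*\gamma+q^*\theta$ reduced modulo $1$ to $[-\frac12,\frac12)$. Then
$$b=\theta+b'-\jmath^*\zeta-\de\gamma'$$
is an integer cochain with $\de b=c$.

Consider cells of diameter $\le r$. On them $|b'|\le1$ for large $\La$, so $|b|\le2n+2$. Such a cell with $b\ne0$ is located in $W(R)$, where $R$ depends on $r$ but not on $\La$.

\emph{Step 2: a map to the sphere.} Order the vertices of $N$. Evaluating at the points $x_V$ turns $b$ and $c$ into simplicial cochains on $N$. The rule $V\mapsto\phi(x_V)$ defines a simplicial map $\phi:N\to\Delta^n$, and $c(\tau)$ is the degree of $\phi:\partial\tau\to\partial\Delta^n$ for each $n$-simplex $\tau$.

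Define $g:N\to\partial\Delta^n$ as follows. Put $g=\phi$ on each simplex having no $(n-1)$-face with $b\ne0$. If such a simplex is $n$-dimensional, then $c$ vanishes on it, so its image lies in $\partial\Delta^n$. On an $(n-1)$-simplex $\tau$ with $b(\tau)\ne0$, change $\phi$ relative to $\partial\tau$ by degree $-b(\tau)$. On the boundary of each remaining $n$-simplex the degree is now $c-\de b=0$, so $g$ extends.

Make all choices piecewise linear and dependent only on the values of $\phi$ and $b$ on the ordered simplex and its faces. There are finitely many cases, so $g$ is $K$-Lipschitz on simplices with $K=K(n)$. Then $g$ is $2K$-Lipschitz on $N$. Indeed, for points $y,y'$ with intersecting supports, the normalization of the coordinatewise minimum lies in a common face and within distance $|yy'|$ of each; for disjoint supports $|yy'|=2$.

\emph{Step 3: the covering.} The sets $G_i=\{x:g_i(p(x))>0\}$ cover $\Ga$ with multiplicity $\le n$ and Lebesgue number $\ge L/(2K(n+1))$.

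Let $x\in G_i$, and consider the smallest simplex containing $p(x)$. Either $g=\phi$ on it, and then it has a vertex $V$ with $x_V\in A_i$; or $b\ne0$ on one of its faces. In both cases $\dist(x,A_i)\le\La+R+r$, which is less than $4\La/3$ for large $\La$. So $G_i$ splits into uniformly bounded pieces at mutual distances $\ge\La/3$. For large $\La$ these pieces form a covering with the same bounds on multiplicity and Lebesgue number. Since $K$ does not depend on $L$, we get $\asdim\Ga\le n-1$.
\end{proof}

\subsection{Existence of descents}

\begin{lem}\label{l:descent}
An infinite group $\Ga$ has a descent if it is automatic, or if it acts geometrically on a proper CAT(0) space or on a proper geodesic hyperbolic space.
\end{lem}

\begin{proof}
In each case there are a function $\lambda_0:\Ga\to\Z_{\ge0}$ and points $x[t]\in\Ga$, $t\ge0$, with these properties: $x[0]=1$; $x[t]=x$ for $t\ge\lambda_0(x)$; the maps $\lambda_0$ and $(x,t)\mapsto x[t]$ are Lipschitz; and $\lambda_0(x[t])-t$ is bounded for $t\le\lambda_0(x)$.

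For an action, let $\lambda_0(x)$ be $|o\,xo|$ rounded up, and approximate a geodesic from $o$ to $xo$ by orbit points. For an automatic group, take an automatic structure with uniqueness. Let $\lambda_0(x)$ be the length of the normal form of $x$, and $x[t]$ its prefix of length $t$. The function $\lambda_0$ is Lipschitz by the bounded length difference lemma \cite[Lemma~2.3.9]{Ep}. The last property follows because every prefix is completed to a normal form by a word of bounded length.

The maps $D'_tx=x[\lambda_0(x)-t]$ satisfy the conditions for a descent wherever $t\le\lambda_0(x)$. Choose $g_k$ with $\lambda_0(g_k)\to\infty$. By local finiteness, along a subsequence the maps $x\mapsto\lambda_0(g_kx)-\lambda_0(g_k)$ and $x\mapsto g_k^{-1}D'_t(g_kx)$ converge pointwise for all $t$. The limits form a descent.
\end{proof}

\subsection{Building blocks for the example}\label{s:blocks}

Consider the groups of Stallings--Bieri type
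$$G_{p,q}=\langle s,x_1,\dots,x_p,y_1,\dots,y_q\mid[x_a,s^my_js^{-m}]\ \text{for all }a,j\text{ and }m\in\Z\rangle.$$
Such a group is $(\Phi\times\Phi')\rtimes\langle s\rangle$, where $\Phi$ and $\Phi'$ are free on the $s$-conjugates of the $x_a$ and of the $y_j$. It embeds in a product of two free groups, so it has finite asymptotic dimension. The presentation is aspherical: in the infinite cyclic cover of its complex, collapsing the $s$-line leaves a product of two roses. Hence the relators form a basis of the module of 1-cycles of the Cayley graph. We call the translates of the relators with $m\in\{0,1\}$ \emph{short loops}.

\begin{lem}\label{l:short}
A finitely supported integer 1-cochain $k$ on the Cayley graph of $G_{p,q}$ that vanishes on short loops is the coboundary of a finitely supported integer function.
\end{lem}

\begin{proof}
For a word $w$, let $J(w)(g)$ be the value of $k$ on the path $w$ starting at $g$. Then $J$ is a crossed homomorphism from the group presented by the short relators to the module $\Z G_{p,q}$. We have $\langle x_1,y_1\rangle\cong\Z^2$ and $H^1(\Z^2;\Z[\Z^2])=0$. So after subtracting a coboundary, $J(x_1)=J(y_1)=0$.

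Suppose $u'u=uu''$ and $J(u')=J(u'')=0$. Then $J(u)$ is $u'$-invariant, so it is zero if $u'$ has infinite order in $G_{p,q}$. Applying this to the short relators gives $J=0$ on all $x_a$, all $y_j$, and $sy_1s^{-1}$. Applying it to $(sy_1s^{-1})s=sy_1$ gives $J(s)=0$.
\end{proof}

Put $E=G_{1,1}$ and $G=G_{2,20}$. Let $z=(\xi,\upsilon)$ be a pair of nontrivial words, in the $x_a$ and in the $y_j$ respectively. We write $z[m]$ for the word $[\xi,s^m\upsilon s^{-m}]$ and for the corresponding 1-cycle in the Cayley graph of $G$, and call $m$ its \emph{level}. Let
$$z_0=(x_1,y_1),\qquad z_*=(x_1,y_1y_2\cdots y_{20}),$$
and let $z_1,\dots,z_{39}$ be the pairs
$$(x_2,y_j)\ (j\text{ odd}),\qquad(x_1,y_j)\ (j\text{ even}),\qquad(x_1x_2,y_jy_{j+1})\ (1\le j\le19).$$

\begin{lem}\label{l:basis}
The words $z_i[m]$, $0\le i\le39$, $m\in\Z$, are the relators of an aspherical presentation of $G$. Those of level $m$ imply all the original relators of level $m$. Moreover, $z_*[m]-10z_0[m]$ is a signed sum of a bounded number of translates of $z_1[m],\dots,z_{39}[m]$.
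\end{lem}

\begin{proof}
Put $\bar y_j=s^my_js^{-m}$. The new relators of level $m$ say that $\bar y_1$ commutes with $x_1$ and $x_2$. If $\bar y_j$ commutes with both, they imply that $\bar y_{j+1}$ commutes with $x_1x_2$ and with one of $x_1,x_2$, hence with both. So they imply the original relators.

Consider the $2\times20$ rectangle with sides $x_1x_2$ and $\bar y_1\cdots\bar y_{20}$. Its 40 squares are translates of the original relators of level $m$. Color them as a checkerboard, with the corner square $z_0[m]$ white. Up to translation, $z_1[m],\dots,z_{39}[m]$ are the 20 black squares and the 19 blocks of size $2\times2$. Together with $z_0[m]$ they arise from the 40 squares by a unitriangular change of basis. This proves asphericity.

Modulo black squares and blocks, the white squares of adjacent columns are negatives of each other. So the ten white squares of the first row all equal $z_0[m]$. The sum of the first row is $z_*[m]$.
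\end{proof}

For $a\ge1$ and $b\in\Z$ we use two kinds of homomorphisms:
\begin{align*}
z[am+b]&:E\to G,&&s\mapsto s^a,\quad x_1\mapsto\xi,\quad y_1\mapsto s^b\upsilon s^{-b};\\
G[am+b]&:G\to G,&&s\mapsto s^a,\quad x_1\mapsto x_1,\quad x_2\mapsto x_2,\quad y_j\mapsto s^by_js^{-b}.
\end{align*}
They are injective, as the semidirect product description shows. The first sends the $m$-th relator of $E$ to the word $z[am+b]$, which explains the notation. The second sends $z_i[m]$ to $z_i[am+b]$.

\section{Proofs}

In the next two propositions $X=X_1\times\dots\times X_n$ is as in Theorem~\ref{t:hyp}, and $\de_0,\kappa$ are common to all factors.

\begin{pro}\label{p:upper}
$\lasdim X\le\asdim\cS+n$.
\end{pro}

\begin{proof}
Let $k=\asdim\cS<\infty$, and fix $(4\de_0+1,M,k+1)$-coverings of all members of $\cS$. Consider the map $x\mapsto(|ox_i|)_i\in\R^n$. Let $A$ be the preimage of $\prod[a_i,a_i+R]$, where we may assume $a_i\ge0$.

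Given $L$, put $r_i=\max\{0,a_i-L\}$ and project $A$ to $\prod S_i(r_i)$ by $x_i\mapsto x_i(r_i)$. This moves points by at most $R+L$. By (\ref{e:tree}), points at distance $<L$ go to points at distance $\le4\de_0$. Taking preimages gives an $(L,M+2R+2L,k+1)$-covering of $A$. Now apply the Hurewicz theorem.
\end{proof}

\begin{pro}\label{p:lower}
$\asdim X\ge\asdim\cS+n$.
\end{pro}

\begin{proof}
Let $k=\asdim X<\infty$. Then $k\ge n$, since $X$ contains arbitrarily large cubes. For $s\in\R$, give $S_i(r)$ the metric $\rho_s=e^{\kappa(r-s)}\rho$. By (\ref{e:rho}),
\begin{equation}\label{e:rs}
\tfrac12e^{\kappa(|xy|/2-s)}\le\rho_s(x,y)\le e^{\kappa(|xy|/2-s)}\qquad(x\ne y).
\end{equation}
Let $\cF$ consist of all products $\prod(S_i(r_i),\rho_s)$ with $r_i\ge0$ and $s\in\R$. We claim that the spaces $Y\times[0,1]^n$, $Y\in\cF$, have $\udim\le k$. As in \cite{Le}, the unit intervals will come from long radial segments.

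Fix $\varepsilon>0$ and a $(4\de_0+1,M,k+1)$-covering of $X$ with $M>0$. Put $T=M/\varepsilon$, and choose $b$ with $e^{\kappa(T+M/2-b)}\le\varepsilon$. Let $Y\in\cF$ have parameters $r_i$ and $s$.

If $s<b$, distinct points of $Y$ are at distance $\ge\frac12e^{-\kappa b}$. In this case use products of points with the members of a fixed $(n+1)$-colored covering of the cube of mesh $\le\varepsilon$.

If $s\ge b$, define $g_i:S_i(r_i)\times[0,1]\to X_i$ as follows. If $r_i\ge s-b+T$, put $g_i(x,t)=x(r_i-s+b-Tt)$. Otherwise put $g_i(x,t)=\gamma_i(Tt)$, where $\gamma_i$ is any geodesic segment of length $T$.

Suppose $\rho_s(x,y)<\frac12e^{-\kappa b}$ and $|t-t'|<1/T$. Then $|xy|/2\le s-b$, and (\ref{e:tree}) gives $|g_i(x,t)g_i(y,t')|<4\de_0+1$. Conversely, suppose $|g_i(x,t)g_i(y,t')|\le M$. Then $|t-t'|\le\varepsilon$. In both cases of the definition $|xy|\le2(s-b+T)+M$, so $\rho_s(x,y)\le\varepsilon$.

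Hence the preimage of our covering under $\prod g_i$ has mesh $\le\varepsilon$. Its members of one color are at distance $\ge\min\{1/T,\frac12e^{-\kappa b}\}$. This proves the claim.

By Lemma~\ref{l:cube}, all members of $\cF$ have $(L_0,1,k-n+1)$-coverings for some $L_0>0$. Given $L$, choose $s\ge0$ with $e^{\kappa(L/2-s)}\le L_0$. By (\ref{e:rs}), in the original metrics the coverings for this $s$ are $(L,2s+2/\kappa,k-n+1)$-coverings of the members of $\cS$.
\end{proof}

We turn to the example. Let $\Ga$ be the multiple HNN extension of $G$ with one stable letter for each pair of embeddings in the table. The letter conjugates the source embedding to the target embedding.
$$\begin{array}{clll}
\text{type}&\text{source}&\text{target}&\\\hline
\mathrm A&G[m]&G[6m+1]&\\
\mathrm A&G[m]&G[6m+3]&\\
\mathrm C&z_i[m]&z_0[240m+6i+4]&0\le i\le39\\
\mathrm M&z_*[2m]&z_0[6m+2]&\\
\mathrm P&z_i[2m]&z_i[2m+2]&1\le i\le39\\
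\mathrm Q&z_0[6m]&z_0[6m+6]&\\
\mathrm Q&G[6m+5]&G[6m+11]&
\end{array}$$
Type Q serves only to make the presentation finite. An HNN extension of a group of finite asymptotic dimension has finite asymptotic dimension \cite{BD}, so $\asdim\Ga<\infty$.

\begin{pro}\label{p:asph}
The HNN relators on the generators of the edge groups, together with the words $z_i[0]$ and $z_i[-1]$ for $0\le i\le39$, form a finite aspherical presentation of $\Ga$.
\end{pro}

\begin{proof}
Use the presentation of Lemma~\ref{l:basis} for $G$. Each relator of an edge group has two images in $G$, and their levels have different absolute values. We match the relator with the image whose level has the larger absolute value. For types A, C and M this is the target.

This matching is a bijection onto the set of $z_i[m]$ with $m\ne0,-1$. Indeed, levels $1,3\bmod6$ are accounted for by type A, and levels $5\bmod6$ by type Q. The even levels of $z_i$ with $i\ge1$ are accounted for by type P. The levels $0,2,4\bmod6$ of $z_0$ are accounted for by types Q, M, C respectively. By induction on $|m|$ and Lemma~\ref{l:basis}, every $z_i[m]$ follows from the stated relators.

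Let $Z$ be the universal cover of the finite presentation complex. It is a subcomplex of the contractible tree of spaces $\hat Z$ built from the aspherical presentations of the vertex and edge groups. The additional 2-cells of $\hat Z$ are the translates of the $z_i[m]$ with $m\ne0,-1$. Its 3-cells correspond to the translates of relators of edge groups. By the matching, the boundary map of the pair $(\hat Z,Z)$ is triangular with respect to $|m|$, with units on the diagonal. So it is an isomorphism. Hence $Z$ is acyclic, and therefore contractible.
\end{proof}

The complex $Z$ is locally finite and lies over the Bass--Serre tree. Over a vertex $v$ lies a \emph{vertex space} $Z_v$, which is the Cayley graph of $G$ with the translates of 80 two-cells. Over an edge $e$ lies a \emph{corridor}, which is the Cayley graph of the edge group times an interval. A 1-cycle $z$ in that graph gives a 2-chain $z\times e$, whose boundary is the difference of the two images of $z$. Each $Z_v$ is the source of exactly two corridors of type A. For each of them, the Cayley graph of the edge group is identified with the whole 1-skeleton of $Z_v$.

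We consider real 2-chains $w$ with $\|w\|_1<\infty$, called $l_1$-chains.

\begin{lem}\label{l:fill}
Let $z$ be a finite 1-cycle in $Z_v$, and $e$ a corridor at $v$. Then $z$ bounds an $l_1$-chain lying on the same side of $e$ as $Z_v$.
\end{lem}

\begin{proof}
Let $m$ be even. For $i\ge1$, the cycle $z_i[m]$ is joined to a translate of $z_i[0]$ by $|m|/2$ annuli of type P, and $z_i[0]$ bounds a cell. So $z_i[m]$ bounds a chain of norm $O(m^2+1)$. Using Lemma~\ref{l:basis} and one annulus of type M, we find that $10z_0[m]$ is homologous to a translate of $z_0[3m+2]$ by a chain of norm $O(m^2+1)$.

Iterate this, giving the $j$-th chain the weight $10^{-j}$. Its level is $O(3^j)$ and its norm is $O(9^j)$, so the series converges in $l_1$. The remaining boundary after $j$ steps has norm $O((3/10)^j)$. Thus $z_0[m]$ bounds an $l_1$-chain.

Using corridors of type C, we see that every $z_i[m]$ bounds an $l_1$-chain. So does every finite cycle in a vertex space, and the construction never crosses a corridor of type A. Now push $z$ through a corridor $f\ne e$ of type A with source $Z_v$, and fill its image in this way. The filling stays beyond $f$.
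\end{proof}

\begin{pro}\label{p:rigid}
There is $\eta>0$ with the following property. Let $k$ be a finitely supported integer 2-cochain on $Z$ such that $|k(w)|\le\eta\|w\|_1$ for all $l_1$-cycles $w$. Then $k$ is the coboundary of a finitely supported integer cochain.
\end{pro}

\begin{proof}
Let $f$ be a corridor of type A with source $Z_v$. Lemma~\ref{l:fill} provides two kinds of $l_1$-cycles.
\begin{itemize}
\item[(a)] For a 2-cell $\tau$ of $Z_v$, take $\tau$, the annulus $\partial\tau\times f$, and a filling beyond $f$.
\item[(b)] Let $e\ne f$ be a corridor at $v$, let $z$ be a short loop of its edge group, and let $z'$ be the image of $z$ in $Z_v$. Take $z\times e$, the annulus $z'\times f$, and fillings beyond $e$ and beyond $f$.
\end{itemize}
There are finitely many such configurations up to the action of $\Ga$. So the cycles can be chosen with norms at most some $C$. Put $\eta=1/(2C)$.

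Choose a root of the tree. The \emph{block} of $v$ consists of the 2-cells of $Z_v$ and of the corridors leading from $v$ away from the root. Among the vertices on whose blocks $k\ne0$, take $v$ farthest from the root. At least one corridor $f$ of type A with source $Z_v$ belongs to the block of $v$.

Each edge of $Z_v$ occurs exactly once in the boundaries of the cells of $f$. So by adding the coboundary of a finitely supported integer cochain on $Z_v$ we can make $k$ vanish on $f$. This changes $k$ only on the blocks of $v$ and of its parent, and preserves the hypothesis.

Now $k$ vanishes on $f$ and beyond all corridors of the block. So its value on the cycle (a) is $\pm k(\tau)$. For $e$ in the block, its value on the cycle (b) is $\pm k(z\times e)$. These are integers of absolute value $\le\frac12$, so they vanish. Thus $k=0$ on $Z_v$. By Lemma~\ref{l:short}, on each corridor of the block $k$ is the coboundary of a finitely supported integer cochain on the edges crossing that corridor. Subtracting these makes $k$ vanish on the block of $v$.

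Repeat the procedure. The support only moves toward the root, so after finitely many steps $k=0$.
\end{proof}

\begin{pro}\label{p:three}
$\asdim\Ga\ge3$.
\end{pro}

\begin{proof}
The group $\Ga$ contains $\Z^2$ and has a finite 2-dimensional classifying space. So $H^2(\Ga;\Z\Ga)\ne0$, and $\asdim\Ga\ge2$ by Lemma~\ref{l:homotopy}. Suppose $\asdim\Ga=2$. Let $F$ be the cellular chain complex of $Z$, and take the cochains of sect.~\ref{s:cochains} with $n=2$ and $\La$ large.

The cochains $\iota^*c$, $\iota^*c'$, $\iota^*\theta$ are supported in $W(R)$, with $R$ independent of $\La$. The set $W(R)$ is the union of bounded sets $W_\alpha$, where $\alpha=(U_0,U_1,U_2)$ runs over triples of members of colors $0,1,2$, and $W_\alpha$ consists of the points within $\La+R$ of each $U_i$. These sets are at mutual distances $\ge\La-2R$.

Let $k_\alpha$ be the restriction of $\iota^*c$ to $W_\alpha$. By (\ref{e:prism}), it is the sum of a cochain of norm $O(1/\La)$ and the coboundary of a finitely supported real cochain. For large $\La$, Proposition~\ref{p:rigid} shows that every $k_\alpha$ represents $0$ in $H^2(\Ga;\Z\Ga)$.

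On the other hand, these classes generate $H^2(\Ga;\Z\Ga)$. Indeed, any finitely supported integer 2-cocycle $k$ is cohomologous to $(\jmath\nu\psi_*\iota)^*k$. Consider a cell $(x_0,x_1,x_2)$ of diameter $<\La$. If two of the colors $\phi(x_j)$ coincide, both $\nu\psi_*$ and $c$ vanish on it. Otherwise the members $U(x_j)$ form a triple $\alpha$, and $\nu\psi_*$ sends the cell to $c(x_0,x_1,x_2)$ times a chain depending only on $\alpha$. So $(\jmath\nu\psi_*\iota)^*k$ is a finite integer combination of the $k_\alpha$. Hence $H^2(\Ga;\Z\Ga)=0$, a contradiction.
\end{proof}

\subsection{Proof of main results}

\begin{proof}[Proof of Theorem~\ref{t:hyp}]
The first formula follows from Propositions~\ref{p:upper} and~\ref{p:lower}, since $\asdim\le\lasdim$.

Let $X_i$ be visual, with a visual metric of parameter $a$. For $\xi\in\di X_i$ and $r\ge0$, choose $x$ with $(x|\xi)\ge r$ and put $\xi(r)=x(r)$. By (\ref{e:tree}),
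$$|\xi(r)\xi'(r)|=2\log_a(1+a^r|\xi\xi'|)+O(1).$$
By visuality the points $\xi(r)$ are $O(1)$-dense in $S_i(r)$. So $a^r\di X_i$ and $S_i(r)$ are coarsely equivalent uniformly in $r$, and $\asdim\cS=\asdim\cB$.

The family $\cB$ is closed under dilations, so $\ldim\cB\le\asdim\cB$ by sect.~\ref{s:dim}. Conversely, suppose all members have $(L_0,M_0,k+1)$-coverings, and let $L\ge L_0$. Put $t=L/L_0$. The members with all $a_i\ge t$ have $(L,tM_0,k+1)$-coverings. In an arbitrary member, the factors with $a_i<t$ have diameter $O(t)$. Project them away and pull back a covering of the product of the other factors. This gives $\asdim\cB\le k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:morita}]
We have $\ldim Y=\udim\{aY:a\ge1\}$, and similarly for $Y\times[0,1]$. The space $a(Y\times[0,1])$ contains $aY\times[0,1]$. So Lemma~\ref{l:cube} gives $\ldim(Y\times[0,1])\ge\ldim Y+1$. The opposite inequality is the product theorem for $\ldim$, see \cite{BS}.
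\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:groups}]
For finite groups the statements are clear. Let $\Ga$ be infinite and $n=\asdim\Ga$. Lemma~\ref{l:homotopy} gives $n\ge d$. If $n\ge d+2$, or if $n=d+1$ under a hypothesis of (2), then Lemmas~\ref{l:round} and~\ref{l:drop} contradict each other. This proves (1) and (2).

The group $\Ga\times\Z$ is of type $FP_\infty$, has finite asymptotic dimension, and has a descent. The K\"unneth formula gives $d(\Ga\times\Z)=d+1$. So (3) follows from (2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:cat}]
The product $\Ga$ of the groups acts geometrically on $Y=\prod Y_i$. By Theorem~\ref{t:groups} and Lemma~\ref{l:descent}, $\asdim\Ga=d(\Ga)$. The groups $H^k(\Ga;\Z\Ga)$ are the reduced \v Cech cohomology groups of $\di Y$ in degree $k-1$. By \cite{GO}, the boundary of a noncompact cocompact proper CAT(0) space has nonzero reduced cohomology in degree $\dim\di Y$. Hence $d(\Ga)=\dim\di Y+1$.

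Finally, $\di Y$ is the join of the $\di Y_i$. By the countable sum theorem and Morita's theorem, its dimension is $\dim\prod\di Y_i+n-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:example}]
For the group of Proposition~\ref{p:asph} we have $d(\Ga)=2$ and $\asdim\Ga<\infty$. Theorem~\ref{t:groups} gives $\asdim\Ga\le3=\asdim(\Ga\times\Z)$, and Proposition~\ref{p:three} gives equality.
\end{proof}

\section{Applications}

Theorem~\ref{t:groups} turns finiteness results for the asymptotic dimension into exact values.

1) Mapping class groups of surfaces of finite type are automatic \cite{Mos} and have finite asymptotic dimension \cite{BBF}. Hence their asymptotic dimension equals their virtual cohomological dimension, which was computed by Harer \cite{Ha}. For the closed orientable surface $\Sigma_g$ of genus $g\ge2$,
$$\asdim\operatorname{Mod}(\Sigma_g)=4g-5.$$
This was known in genus at most $2$ \cite{BF}. The upper bound of \cite{BHS} for general $g$ is quadratic.

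2) Finitely generated Coxeter groups are CAT(0) and have finite asymptotic dimension \cite{DJ}. Hence $\asdim W=\vcd W$ for every such group $W$. By \cite{Wr}, Corollary~\ref{c:cat} also applies to all infinite groups acting geometrically on CAT(0) cube complexes.

3) For a closed aspherical manifold $M$, the number $\asdim\pi_1(M)$ is either $\dim M$ or $\infty$. The value $\infty$ occurs \cite{Sa}, so the finiteness hypothesis of Theorem~\ref{t:groups} cannot be dropped.

4) Let $\Ga_1,\Ga_2$ have finite classifying spaces and finite asymptotic dimension, and let one of them have a descent. Then
$$\asdim(\Ga_1\times\Ga_2)=\cd(\Ga_1\times\Ga_2).$$
If $\Ga_1$ has a descent, the formula $\cd(\Ga_1\times\Ga_1)=2\cd\Ga_1$ of \cite{Dr2} gives $\asdim(\Ga_1\times\Ga_1)=2\asdim\Ga_1$.

\end{document}
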